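\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\M}{\mathbb M}
\newcommand{\C}{\mathcal C}
\newcommand{\V}{\mathcal V}
\newcommand{\eps}{\epsilon}

\title{Stochastic Volterra Equations and the Classification of\\ Scaling Limits of Crump--Mode--Jagers Processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all scaling limits, as random measures on the time axis, of Crump--Mode--Jagers branching processes started from a large number of newborn ancestors. The life law may vary arbitrarily along the sequence, and no moment, criticality or regular variation assumption is made. A non-degenerate limit exists if and only if an explicit sequence of operators converges to a conservative operator of L\'evy--Khintchine type. These operators are in one-to-one correspondence with the limit laws. This is the counterpart, for general branching processes, of the theorems of Lamperti and Grimvall. When the limiting birth measure has a locally finite and diffuse mean, it is the unique weak solution of a stochastic Volterra equation, and an integral test decides whether it has a density. Continuous-state branching processes, rough square-root processes and the local times of spectrally positive stable processes are particular cases.

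\medskip\noindent
\emph{MSC2020:} Primary 60J80, 60F17, 60H20; secondary 60G57, 60J55.

\noindent
\emph{Keywords:} Crump--Mode--Jagers process, scaling limit, stochastic Volterra equation, branching mechanism, Laplace functional, local time.
\end{abstract}

\tableofcontents

\section{Introduction}

The large population limits of Galton--Watson processes have been understood for fifty years. Lamperti \cite{Lamperti} identified them as the \emph{continuous-state branching processes} (CB-processes), and Grimvall \cite{Grimvall} gave a necessary and sufficient condition for convergence. In a \emph{Crump--Mode--Jagers process} (CMJ-process), an individual bears children at the ages given by an arbitrary point process; see \cite{Jagers}. As Lambert and Simatos \cite{LS} pointed out, much less is known about the scaling limits of these processes.

The known examples show that the limits need not be Markovian. Nearly critical Hawkes processes with heavy-tailed kernels lead to rough square-root processes \cite{JR16}. Binary homogeneous CMJ-processes with heavy-tailed life-lengths converge to local times of spectrally positive L\'evy processes \cite{Lambert,LS}. In the stable case, Xu \cite{Xu} showed that these local times solve a \emph{stochastic Volterra equation} (SVE) of a new kind, in which the shape of the kernel depends on the size of the jump. He proposed to regard the solution as a non-Markovian CB-process.

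These examples raise three questions, which this paper answers.
\begin{itemize}
\item What are all the non-Markovian CB-processes, that is, all the scaling limits of CMJ-processes?
\item Exactly which sequences of CMJ-processes converge to a given limit?
\item Which limits are functions of time, like local times, and which are singular measures?
\end{itemize}

\subsection{Overview of main results}

Consider any sequence of CMJ-processes with $k_n\to\infty$ ancestors. Let $B_n$ be the rescaled measure of birth times. We attach to the $n$-th process a nonlinear operator $\Psi_n$, which is the rescaled generating functional of a single life.

The first main result, Theorem~\ref{T1}, states that $B_n$ has a non-zero limit $B$ if and only if $\Psi_n$ converges to a conservative \emph{branching mechanism} $\Psi$. Such a mechanism has a L\'evy--Khintchine form, and its L\'evy measure $\nu$ lives on the space of measures on $[0,\infty)$. A point $\mu$ of that space describes the ages at which one exceptional individual bears a macroscopic number of children. The theorem also covers the population counted with an arbitrary random characteristic.

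The second main result, Theorem~\ref{T2}, states that conservative mechanisms parametrize the limit laws bijectively. It also shows that no other limit arises if one only assumes convergence of the population size.

The remaining results describe the limits that have a locally finite and diffuse mean $U=\E[B]$. They are the unique weak solutions of an SVE (Theorem~\ref{T3}). Moreover, $B$ has a density $Z$ if and only if $U$ has a density $u$ with
\begin{equation}\label{test}
\int_0^1\Big(c\,u(t)^2+\int\big(u*\mu(t)\big)\wedge\big(u*\mu(t)\big)^2\,\nu(d\mu)\Big)dt<\infty ,
\end{equation}
where $c$ is the Gaussian coefficient of $\Psi$ (Theorem~\ref{T4}). In that case
\begin{equation}\label{SVEZ}
Z(t)=u(t)+\int_0^tu(t-s)M(ds)+\int_0^t\!\!\int u*\mu(t-s)\,\widetilde J(ds,d\mu).
\end{equation}
Here $M$ is a continuous martingale with $d\langle M\rangle_s=2cZ(s)ds$, and $\widetilde J$ is a compensated point measure with intensity $Z(s)\,ds\,\nu(d\mu)$. A uniform version of \eqref{test} gives convergence of the population sizes as functions (Theorem~\ref{T5}). The kernel in \cite{Xu} corresponds to $c=0$ and $\mu(dx)=\mathbf 1_{[0,y]}(x)dx$.

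\subsection{Methodologies}

The main difficulty is the necessity of the criterion. One must recover the law of a single life from the convergence of the whole population, and there are two obstacles.
\begin{itemize}
\item The population is not Markovian and its generations overlap, so the increments of a random walk cannot be read from it.
\item Means may be infinite, so there is no renewal equation or resolvent to start from.
\end{itemize}
We use a maximum principle instead. We take two Laplace exponents of the population, one of them small and shifted in time, and scale the other down until the two graphs touch. At the touching point, the difference of their equations is the expectation of a non-negative random variable. This variable controls the number of children and their birth ages at the same time (Lemma~\ref{key}), which gives compactness of $\{\Psi_n\}$.

For the necessity of \eqref{test}, we let the test function in the nonlinear Volterra equation shrink to a Dirac mass. The limit satisfies $v=U*(\delta_0-F)$ for some measure $F\geq0$. Either $v=0$, or $\delta_0-F$ has a non-negative convolution inverse. In the second case, the integrability of the nonlinear term passes from $v$ to $u$ by convexity.

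\subsection{Related literature}

Sagitov \cite{Sagitov} obtained limit theorems for critical CMJ-processes under regular variation assumptions, and Kaj and Sagitov \cite{KS} studied spatial versions. Schertzer and Simatos \cite{SS} studied height and contour processes of CMJ-forests. Limits with $\nu=0$ arise from Hawkes processes in \cite{JR15,JR16,JuR}. Xu \cite{XuH} extended these results to kernels that are general potential measures; see \cite{AJ,AAS} for the corresponding equations. Limits with $\mu(dx)=\mathbf 1_{[0,y]}(x)dx$ appear in \cite{LS,Xu,XuG}, and related ones in \cite{HXZ}. These works treat particular classes of life laws. To our knowledge, neither a classification nor a necessary and sufficient condition was available for general CMJ-processes.

Several ideas below are borrowed. Our mechanisms have the form familiar from superprocesses with non-local branching \cite{DKS,Li}, with birth time as the spatial variable. The comparison of a solution with a multiple of another is a classical device for concave operators \cite{Kr}. The use of Dirac data to study absolute continuity follows Fleischmann \cite{Fl}, and the measure $F$ is reminiscent of the reduced measures of \cite{BMP}. Weak uniqueness is proved by the duality method of \cite{ALP,AJ,Xu}.

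\smallskip
\emph{\textbf{Organization of this paper.}} Section~\ref{S2} states the results. Section~\ref{S3} studies compactness of mechanisms. Sufficiency of the criterion is proved in Section~\ref{S4} and necessity in Section~\ref{S5}. Sections~\ref{S6} and~\ref{S7} treat the SVE and densities. Section~\ref{S8} returns to local times.

\smallskip
\emph{\textbf{Notation.}} Let $\M$ be the space of Radon measures on $[0,\infty)$ with the vague topology, and write $|\mu|_T=\mu([0,T])$. Let $\C$ be the set of continuous functions $f:\mathbb R\to[0,\infty)$ that vanish near $-\infty$. Let $\C^1$ be the subset of $C^1$ functions, and $\C_0$ the subset of functions vanishing on $(-\infty,0]$. We write $f*\mu(t)=\int f(t-x)\mu(dx)$.

Put $\phi(x)=e^{-x}-1+x$ for $x\ge0$. This function is increasing, convex and comparable to $x\wedge x^2$, and $\phi(Lx)\le L^2\phi(x)$ for $L\ge1$. We fix a smooth probability density $q$ supported in $(0,1)$, and set $q_\eps=\eps^{-1}q(\cdot/\eps)$ and $\iota(t)=t^+\wedge1$. The constant $C$ may change at each occurrence.

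\section{Preliminaries and main results}\label{S2}

\subsection{Crump--Mode--Jagers processes}

For each $n$, let $(\xi_n,\chi_n)$ be a random element of $\M^2$, where $\xi_n$ is a point measure. Each individual $i$ carries an independent copy $(\xi_{n,i},\chi_{n,i})$. If $i$ is born at time $\sigma_i$, it has one child at time $\sigma_i+x$ for each atom $x$ of $\xi_{n,i}$, counted with multiplicity. The measure $\chi_{n,i}$ is its \emph{characteristic}. Any rescaling of time is included in the law of $(\xi_n,\chi_n)$.

The population starts from $k_n$ ancestors born at time $0$. Our only standing assumptions are that $k_n\to\infty$ and that, for each $n$, almost surely only finitely many births occur in bounded time. Given constants $\gamma_n>0$, put
\[
B_n=\frac1{\gamma_nk_n}\sum_i\delta_{\sigma_i},\qquad X_n=\sum_i\delta_{\sigma_i}*\chi_{n,i}.
\]
One may take $\chi_n=0$ if only births are of interest. If $\ell_n$ is the life-length and
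\begin{equation}\label{alive}
\chi_n(dt)=z_n^{-1}\mathbf 1_{\{t<\ell_n\}}dt\quad\text{with } z_n\to\infty,
\end{equation}
then the density of $X_n$ is the population size divided by $z_n$.

For $f,g\in\C$ with $f\le k_n$ on $(-\infty,t]$, define
\begin{equation}\label{Psin}
\Psi_n(f,g)(t)=\gamma_nk_n\,\E\Big[e^{-g*\chi_n(t)}\prod_{x\in\xi_n}\Big(1-\frac{f(t-x)}{k_n}\Big)-1+\frac{f(t)}{k_n}\Big].
\end{equation}
For $g,h\in\C_0$, define $v_n=v_n^{g,h}\in\C_0$ by
$(1-v_n/k_n)^{k_n}=\E[e^{-g*X_n-h*B_n}]$ and $v_n\le k_n$. Conditioning on the life of one ancestor gives
\begin{equation}\label{fixed}
1-\frac{v_n(t)}{k_n}=e^{-h(t)/(\gamma_nk_n)}\,\E\Big[e^{-g*\chi_n(t)}\prod_{x\in\xi_n}\Big(1-\frac{v_n(t-x)}{k_n}\Big)\Big].
\end{equation}
Equivalently,
\begin{equation}\label{eqn}
\Psi_n(v_n,g)=\gamma_n(k_n-v_n)\big(e^{h/(\gamma_nk_n)}-1\big).
\end{equation}
Counting one generation at a time shows that $v_n$ is the increasing limit of the iterates of the monotone recursion \eqref{fixed}, started from $0$.

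\subsection{Branching mechanisms}

Put $\kappa(x)=(1-x)^+$ and $\theta(\mu)=1\wedge\int\kappa\,d\mu$.

\begin{definition}
A \emph{branching mechanism} is an operator on $\C^1\times\C$ of the form
\begin{equation}\label{LK}
\begin{split}
\Psi(f,g)={}&af'+bf+cf^2+\int_{(0,\infty)}\big(\kappa(x)f-f(\cdot-x)\big)\Pi(dx)-g*\rho\\
&+\int\big(e^{-f*\mu-g*\eta}-1+\theta(\mu)f\big)N(d\mu,d\eta).
\end{split}
\end{equation}
Here $a,c\ge0$, $b\in\mathbb R$ and $\rho\in\M$. The measures $\Pi$ on $(0,\infty)$ and $N$ on $\M^2\setminus\{0\}$ satisfy, for every $T>0$,
\begin{equation}\label{int}
\int_{(0,T]}x\,\Pi(dx)+\int1\wedge\Big(|\mu|_T^2+\int_{[0,T]}x\,\mu(dx)+|\eta|_T\Big)N(d\mu,d\eta)<\infty.
\end{equation}
We write $\Psi_n\to\Psi$ if $\Psi_n(f,g)(t)\to\Psi(f,g)(t)$ for all $f\in\C^1$, $g\in\C$ and $t\in\mathbb R$.
\end{definition}

For $f\in\C$, the expression $\Psi(f,g)$ is still defined as a distribution; see Section~\ref{split}.

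\begin{definition}
A mechanism is \emph{conservative} if, for all $T,\eps>0$, there is $f\in\C^1$ with $f\le\eps$ on $(-\infty,T]$ and $\Psi(f,0)>0$ on $[0,T]$.
\end{definition}

A CB-process corresponds to $\Psi(f,0)=f'+\psi(f)$. The definition then reduces to the usual non-explosion condition, namely that $0$ is the only non-negative solution of $f'=-\psi(f)$ with $f(0)=0$.

Let $\nu$ be the image of $N$ under $(\mu,\eta)\mapsto\mu$, restricted to $\mu\neq0$. Put $\bar\Pi=\Pi+\int\mu\,\nu(d\mu)$ on $(0,\infty)$. We call $\Psi$ \emph{regular} if $\int\phi(|\mu|_T)\nu(d\mu)<\infty$ for all $T$, and either $a>0$ or $\bar\Pi((0,1])=\infty$. In that case
\[
\Psi(f,0)=\mathcal Df+\V f,\qquad \V f=cf^2+\int\phi(f*\mu)\,\nu(d\mu),
\]
where $\mathcal D$ is linear. For $f\in\C_0\cap\C^1$ and $T\geq1$, there is a constant $d_T$, not depending on $f$, such that
\[
\mathcal Df=af'+d_Tf+\int_{(0,T]}\big(f-f(\cdot-x)\big)\bar\Pi(dx)\quad\text{on }[0,T].
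\]
Let $S$ be the subordinator with drift $a$ and L\'evy measure $\bar\Pi|_{(0,T]}$. Taking Laplace transforms shows that $\mathcal D$ is inverted by convolution with a measure $U\in\M$, given on $[0,T]$ by
\[
U(dx)=\int_0^\infty e^{-d_Tr}\,\PP(S_r\in dx)\,dr .
\]
This is finite because the Laplace exponent of $S$ is unbounded, and diffuse because $S$ is strictly increasing. We call $W(t)=U([0,t])$ the \emph{scale function}. A regular mechanism is conservative: take $f=\lambda U*h$, with $h\in\C$ smooth and positive on $[0,T]$ and with $\lambda$ small.

\subsection{Main results}

\begin{theorem}[Convergence criterion]\label{T1}
The following are equivalent.
\begin{enumerate}
\item[(1)] $(B_n,X_n)$ converges in law in $\M^2$ to a pair $(B,X)$ with $\PP(B\neq0)>0$.
\item[(2)] $\Psi_n\to\Psi$ for some conservative branching mechanism $\Psi$.
\end{enumerate}
In that case, for all $g,h\in\C_0$,
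\begin{equation}\label{Lap}
\E\big[e^{-g*X(t)-h*B(t)}\big]=e^{-v(t)},
\end{equation}
where $v=v^{g,h}$ is the unique solution in $\C_0$ of $\Psi(v,g)=h$.
\end{theorem}

We call $(B,X)$ the \emph{$\Psi$-process}. If $\Psi$ is regular, the equation for $v=v^{0,h}$ is the nonlinear Volterra equation
\begin{equation}\label{VIE}
v=U*(h-\V v).
\end{equation}

\begin{theorem}[Classification]\label{T2}
We have the following.
\begin{enumerate}
\item[(1)] Every conservative mechanism is the limit of the operators \eqref{Psin} for some sequence of CMJ-processes. Distinct conservative mechanisms give distinct laws of $(B,X)$.
\item[(2)] Suppose only that $X_n$ converges in law in $\M$ to some $X$ with $\PP(X\ne0)>0$. Then $\gamma_n$ can be chosen so that the statements of Theorem~\ref{T1} hold along a subsequence.
\item[(3)] If in (2) the characteristic is \eqref{alive}, then $X=\rho*B$. The measure $\rho$ is the sum of a multiple of $\delta_0$ and a measure with non-increasing density.
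\end{enumerate}
\end{theorem}

\begin{remark}\label{imm}
The sufficiency part extends to other initial states. Suppose that (2) of Theorem~\ref{T1} holds, and that the ancestors are born at the atoms of an independent point measure $k_nI_n$ with $I_n\to I$ in law. Given $I_n$, the Laplace functional is $\prod_{x\in k_nI_n}(1-v_n(t-x)/k_n)$. Since $v_n\to v$ locally uniformly (see Section~\ref{S4}), the populations converge, and the limit has Laplace functional $\E[e^{-v*I(t)}]$.
\end{remark}

For a regular mechanism, consider the equation
\begin{equation}\label{SVE}
A(t)=W(t)+\int_0^tW(t-s)M(ds)+\int_0^t\!\!\int W*\mu(t-s)\,\widetilde J(ds,d\mu),\qquad t\ge0.
\end{equation}
A \emph{weak solution} is a continuous, non-decreasing, adapted process $A$ with $\E[A(t)]<\infty$ that satisfies \eqref{SVE} on some filtered space. Here $M$ is a continuous local martingale with $\langle M\rangle=2cA$, and $J$ is an integer-valued random measure with compensator $A(ds)\nu(d\mu)$.

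\begin{theorem}[Stochastic Volterra equation]\label{T3}
Let $\Psi$ be regular. Then $\E[B]=U$, the process $A(t)=B([0,t])$ is a weak solution of \eqref{SVE}, and every weak solution has this law.
\end{theorem}

\begin{theorem}[Existence of a density]\label{T4}
Let $\Psi$ be regular. The measure $B$ is almost surely absolutely continuous if and only if $U$ has a density $u$ satisfying \eqref{test}. Its density then solves \eqref{SVEZ} for almost every $t$. If $U$ has a density but \eqref{test} fails, then $B$ is almost surely singular.
\end{theorem}

\begin{remark}
If $\nu=0$ and $c>0$, the criterion is $u\in L^2([0,1])$. If $u(t)=t^{\alpha-1}$ with $\alpha\in(0,1)$, and $\V f=f^{1+\beta}$ with $\beta\in(0,1]$, then $B$ has a density for $\alpha>\beta/(1+\beta)$ and is singular otherwise.
\end{remark}

\begin{theorem}[Convergence of densities]\label{T5}
Assume the statements of Theorem~\ref{T1}. Suppose that $\chi_n$ has a density bounded by $1/z_n$, where $z_n\to\infty$. Let $Z_n$ be the density of $X_n$, and put $m_n=\E[Z_n]$ and $\V_nf=\gamma_nk_n\E[\phi(f*\xi_n/k_n)]$. Suppose that $\{m_n\}$ is relatively compact in $L^1_{\rm loc}$ and that, for every $T$,
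\[
\sup_n\gamma_nk_n\E\big[\phi(|\xi_n|_T/k_n)\big]<\infty,\qquad
\lim_{L\to\infty}\limsup_{n\to\infty}\int_0^T\V_n\big((m_n-L)^+\big)(t)\,dt=0 .
\]
Then $X$ has a density, and $Z_n$ converges to it in law in $L^1_{\rm loc}([0,\infty))$.
\end{theorem}

Convergence of $Z_n$ in the Skorokhod topology is not determined by the limiting mechanism; see Section~\ref{S8}.

\section{Compactness of branching mechanisms}\label{S3}

Let $N_n$ be $\gamma_nk_n$ times the law of $(\xi_n/k_n,\chi_n)$. As functions of $(\mu,\eta)$, put
\[
P_nf=\prod_{x\in k_n\mu}\Big(1-\frac{f(\cdot-x)}{k_n}\Big),\qquad K_n(f,g)=e^{-g*\eta}P_nf-1+\theta(\mu)f,
\]
\[
w_{n,T}(\mu,\eta)=1\wedge\Big(|\mu|_T\big(|\mu|_T-k_n^{-1}\big)+\int_{[0,T]}x\,\mu(dx)+|\eta|_T\Big).
\]
With $b_n=\int(k_n^{-1}-\theta(\mu))\,dN_n$, we have $\Psi_n(f,g)=b_nf+\int K_n(f,g)\,dN_n$.

\begin{condition}\label{Cond}
For every $T\ge1$,
\begin{enumerate}
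\item[(C1)] $\sup_n\big(|b_n|+\int w_{n,T}\,dN_n\big)<\infty$;
\item[(C2)] $\lim_{L\to\infty}\sup_nN_n(|\mu|_T+|\eta|_T>L)=0$.
\end{enumerate}
\end{condition}

Each $N_n$ is finite, so $\sup_n$ may be replaced by $\limsup_n$ in both lines.

\subsection{Linear and nonlinear parts}\label{split}

We consider a bounded range of times $t$. Choose $T\ge1$ so that all functions involved vanish on $(-\infty,t-T]$. Write $\|\cdot\|$ for the supremum norm up to the largest time considered. Constants may depend on $T$ and on an upper bound for these norms.

Split $\Psi_n(f,g)=\mathcal A_nf+\int R_n(f,g)\,dN_n$, where
\[
\mathcal A_nf=b_nf+\int_{\{|\mu|_T\le1\}}\int_{[0,T]}\big(\kappa(x)f-f(\cdot-x)\big)\mu(dx)\,dN_n .
\]
Thus $R_n(f,g)=e^{-g*\eta}P_nf-1+f*\mu$ if $|\mu|_T\le1$, and $R_n=K_n$ otherwise. For $\varphi\in C_c^\infty(\mathbb R)$,
\begin{equation}\label{lin}
\begin{split}
|\mathcal A_nf-b_nf|&\le C\big(\|f\|+\|f'\|\big)\int w_{n,T}(\mu,0)\,dN_n,\\
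\Big|\int\varphi\,(\mathcal A_nf-b_nf)\,dt\Big|&\le C_\varphi\|f\|\int w_{n,T}(\mu,0)\,dN_n .
\end{split}
\end{equation}
The second bound is obtained by moving the shift from $f$ to $\varphi$.

Bonferroni's inequalities give $0\le P_nf-1+f*\mu\le\|f\|^2|\mu|_T(|\mu|_T-k_n^{-1})$. Also $w_{n,T}=1$ when $|\mu|_T>1$. Hence
\begin{equation}\label{R0}
|R_n(f,0)|\le Cw_{n,T}(\mu,0),\qquad R_n(f,g)\le C\|f\|\,w_{n,T}(\mu,0).
\end{equation}
Since $P_nf\le e^{-f*\mu}$, we also have
\begin{equation}\label{Rbig}
R_n(f,g)\le-\tfrac12\quad\text{if }\|f\|\le\tfrac18\text{ and }f*\mu+g*\eta\ge1.
\end{equation}
On $\{|\mu|_T\le1\}$, the derivative of $R_n$ with respect to the value of $f$ at one atom lies between $0$ and $Ck_n^{-1}\big(1\wedge(|\eta|_T+|\mu|_T-k_n^{-1})\big)$. Summing over the atoms, and treating $\{|\mu|_T>1\}$ and the variable $g$ directly, we get for every $L\ge1$
\begin{equation}\label{Rlip}
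|R_n(f,g)-R_n(\tilde f,\tilde g)|\le CL\big(\|f-\tilde f\|+\|g-\tilde g\|\big)w_{n,T}+2\cdot\mathbf 1_{\{|\mu|_T+|\eta|_T>L\}}.
\end{equation}

A mechanism splits in the same way as $\Psi(f,g)=\mathcal Af+\mathcal R(f,g)$. The terms with $a$, $b$ and $\Pi$ go into $\mathcal A$, and $cf^2-g*\rho$ goes into $\mathcal R$. The same estimates show that $\mathcal Af$ is a distribution for every $f\in\C$. They also show that $\mathcal R(f,g)$ is a continuous function that depends continuously on $(f,g)$ in the supremum norm. This defines $\Psi(f,g)$ for $f\in\C$.

\subsection{Limit points}

\begin{lemma}\label{comp}
Assume Condition~\ref{Cond}. Every subsequence of $\{\Psi_n\}$ has a further subsequence that converges to a branching mechanism $\Psi$. Along it, the following hold for every $g\in\C$.
\begin{enumerate}
\item[(1)] $\Psi_n(f,g)\to\Psi(f,g)$ locally uniformly for $f\in\C^1$.
\item[(2)] $\Psi_n(f_n,g)\to\Psi(f,g)$ as distributions whenever $f_n\to f$ locally uniformly in $\C_0$.
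\end{enumerate}
\end{lemma}

\begin{proof}
Define the continuous function
\[
p(\mu,\eta)=\sum_{j\ge1}2^{-j}\Big(1\wedge\int(j+1-x)^+(\mu+\eta)(dx)\Big).
\]
For each $\eps>0$ there is $T$ such that $w_{n,T}$ is bounded below on $\{p\geq\eps\}$ for large $n$. So the restrictions of $N_n$ to this set have bounded mass by (C1), and they are tight by (C2). We pass to a subsequence along which $N_n\to N$ weakly on $\{p>\eps\}$, for all $\eps$ in a sequence decreasing to $0$. By (C1), the measure $N$ satisfies \eqref{int}. Since $|P_nf-e^{-f*\mu}|\le C/k_n$,
\begin{equation}\label{large}
\int_{\{p>\eps\}}K_n(f,g)\,dN_n\to\int_{\{p>\eps\}}\big(e^{-f*\mu-g*\eta}-1+\theta(\mu)f\big)dN .
\end{equation}

Fix $T$. For small $\eps$ we have $|\mu|_T+|\eta|_T\le C\eps$ on $\{p\le\eps\}$. Integrate the three quantities
\[
x\,\mu(dx),\qquad \eta(dx),\qquad \tfrac12|\mu|_1\big(|\mu|_1-k_n^{-1}\big)
\]
against $N_n$ over this set. By (C1) and a diagonal argument, we may assume that the results converge as $n\to\infty$, the first two vaguely on $[0,T)$. As $\eps\downarrow0$ these limits decrease. Denote their limits, which are consistent in $T$, by $a\delta_0(dx)+x\Pi(dx)$, by $\rho$ and by $c$.

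Let $f\in\C^1$. We have $f(t-x)=f(t)\mathbf 1_{\{x\le1\}}+O(x)$. Expanding $P_nf$ to second order gives, on $\{p\le\eps\}$,
\[
K_n(f,g)=\int\big(\kappa(x)f-f(\cdot-x)\big)\mu(dx)-g*\eta+\tfrac12f^2|\mu|_1\big(|\mu|_1-k_n^{-1}\big)+O(\eps\,w_{n,T}).
\]
The function $x\mapsto(\kappa(x)f(t)-f(t-x))/x$ is continuous with compact support in $[0,\infty)$, and its value at $0$ is $f'(t)-f(t)$. We may assume that $b_n$ converges. Let $n\to\infty$ and then $\eps\to0$. Together with \eqref{large}, this gives $\Psi_n\to\Psi$ with $b=\lim b_n-a$.

By \eqref{lin} and \eqref{Rlip} applied to shifts of $(f,g)$, the functions $\Psi_n(f,g)$ are equicontinuous. This proves (1). For (2), replace $f_n$ and $f$ by $q_\eps*f$ and use (1). The errors are controlled by the second line of \eqref{lin} and by \eqref{Rlip}.
\end{proof}

\subsection{An inequality at a touching point}

\begin{lemma}\label{key}
Let $T\ge1$, $0<\delta\le\vartheta\le1/2$ and $k_n\ge2$. Let $f,\tilde f\in\C$ be bounded by $k_n$ on $(-\infty,t]$. Assume that $\tilde f(t)=\vartheta f(t)$, that $f\ge\delta$ on $[t-\delta,t]$, and that
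\[
\tilde f(t-x)\ge\vartheta f(t-x)+\delta x\mathbf 1_{\{x\le T\}},\qquad x\ge0.
\]
Then, with $C$ depending only on $\delta$ and $T$,
\[
\int w_{n,T}(\mu,0)\,dN_n\le C\big(\vartheta\Psi_n(f,0)(t)-\Psi_n(\tilde f,0)(t)\big).
\]
\end{lemma}

\begin{proof}
Write $k=k_n$, and evaluate everything at $t$. Since $\tilde f(t)=\vartheta f(t)$, the bracket on the right equals $\int(D_1+D_2)\,dN_n$, where
\[
D_1=P_n(\vartheta f)-P_n\tilde f\ge0,\qquad D_2=1-P_n(\vartheta f)-\vartheta(1-P_nf).
\]
Fix $\mu$. Mark each atom $x$ of $k\mu$ independently with probability $f(t-x)/k$, and let $Q$ be the number of marks. Then
\[
D_2=\E\big[1-(1-\vartheta)^Q-\vartheta\mathbf 1_{\{Q\ge1\}}\big]\ge\vartheta(1-\vartheta)\PP(Q\ge2).
\]
Put $j=k|\mu|_\delta$. The variable $Q$ dominates a binomial variable with parameters $j$ and $\delta/k$. Therefore
\[
D_2\ge C^{-1}\big(1\wedge (j(j-1)/k^2)\big).
\]
Put $m=\int_{[0,T]}x\,\mu(dx)$. If $P_n(\vartheta f)\le1/4$, then $D_2\ge1/4$. Otherwise the bound $P_n\tilde f\le e^{-\delta m}P_n(\vartheta f)$ gives $D_1\ge(1-e^{-\delta m})/4$. In both cases $D_1+D_2\ge C^{-1}(1\wedge m)$.

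Finally put $j'=k|\mu|_T$, so that $j'-j\le km/\delta$. If $j'\le2k$, then
\[
j'(j'-1)/k^2\le j(j-1)/k^2+4m/\delta .
\]
If $j'>2k$, then $j\ge k$ or $m\ge\delta$. In all cases $w_{n,T}(\mu,0)\le C(D_1+D_2)$.
\end{proof}

\begin{lemma}\label{conv}
If $\Psi_n\to\Psi$ for a branching mechanism $\Psi$, then Condition~\ref{Cond} holds.
\end{lemma}

\begin{proof}
Take $f\in\C^1$ with $f\le1$ and $f=1$ on $[-T,0]$. Take $\tilde f\in\C^1$ with $\tilde f(s)=(1/2-s)f(s)$ for $s\le0$. Lemma~\ref{key} at $t=0$ shows that $\int w_{n,T}(\mu,0)\,dN_n$ is bounded, for every $T$. By \eqref{lin} and \eqref{R0}, $b_n=\Psi_n(f,0)(0)+O(1)$ is then bounded. Moreover $\int(1-e^{-|\eta|_T})\,dN_n\le-\Psi_n(0,f)(0)$. This proves (C1).

For $\lambda\le1/8$, the estimates \eqref{lin}--\eqref{Rbig} give
\[
\Psi_n(\lambda f,\lambda f)(0)\le C\lambda-\tfrac12N_n\big(|\mu|_T+|\eta|_T\ge1/\lambda\big).
\]
Since $\Psi(\lambda f,\lambda f)(0)\to0$ as $\lambda\to0$, (C2) follows.
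\end{proof}

\section{Laplace functionals and convergence}\label{S4}

\subsection{The nonlinear equation}

Suppose that $v,g\in\C$ and that $\Psi(v,g)$ equals a continuous function $h$ on $(-\infty,T)$. The operator $\mathcal A$ commutes with convolution. Therefore, locally uniformly on $(-\infty,T)$ as $\eps\to0$,
\begin{equation}\label{moll}
\Psi(q_\eps*v,g)=q_\eps*h+\mathcal R(q_\eps*v,g)-q_\eps*\mathcal R(v,g)\longrightarrow h .
\end{equation}

\begin{lemma}\label{uniq}
Let $\Psi$ be conservative and $g,h\in\C_0$. Two functions in $\C_0$ that solve $\Psi(v,g)=h$ on $(-\infty,T)$ agree there.
\end{lemma}

\begin{proof}
Let $v$ and $\hat v$ be two solutions, and let $T'<T$. Take $f\in\C^1$ with $\Psi(f,0)>0$ on $[0,T']$. Put $v_\eps=q_\eps*v$ and $\hat v_\eps=q_\eps*\hat v$. Every term of \eqref{LK} is superadditive. Hence \eqref{moll} gives, for small $\eps$,
\begin{equation}\label{strict}
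\Psi(v_\eps+f,g)\ge\Psi(v_\eps,g)+\Psi(f,0)>\Psi(\hat v_\eps,g)\quad\text{on }[0,T'].
\end{equation}
Suppose that $t_0=\inf\{t:\hat v_\eps(t)>v_\eps(t)+f(t)\}$ is less than $T'$. Then $t_0\ge0$. The two functions agree at $t_0$, and $\hat v_\eps\le v_\eps+f$ before $t_0$. In particular $\hat v_\eps'(t_0)\ge(v_\eps+f)'(t_0)$. Comparing \eqref{LK} term by term at $t_0$ contradicts \eqref{strict}. Thus $\hat v\le v+f$ on $[0,T']$. Since $f$ can be taken arbitrarily small, $\hat v\le v$. The result follows by symmetry.
\end{proof}

The map $(t,\mu)\mapsto g*\mu(t)$ is jointly continuous for $g\in\C$. Consequently, whenever $(B_n,X_n)\to(B,X)$ in law,
\begin{equation}\label{vconv}
v_n^{g,h}\to-\log\E\big[e^{-g*X-h*B}\big]\quad\text{locally uniformly.}
\end{equation}
For $h=0$, this only requires the convergence of $X_n$.

\subsection{Proof for Theorem~\ref{T1}: sufficiency}

Assume (2). Condition~\ref{Cond} holds by Lemma~\ref{conv}. Given $T$ and $\eps$, take $f$ as in the definition of a conservative mechanism. Since $\Psi_n(f,0)\le\gamma_nf$, we have $\liminf\gamma_n>0$.

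Fix $g,h\in\C_0$. By Lemma~\ref{comp}(1), for small $\lambda>0$ and all large $n$,
\[
\Psi_n(f,\lambda g)\ge\gamma_n(k_n-f)\big(e^{\lambda h/(\gamma_nk_n)}-1\big)\quad\text{on }[0,T].
\]
By induction, $f$ dominates every iterate of \eqref{fixed} on $(-\infty,T]$. Thus $v_n^{\lambda g,\lambda h}(T)\le\eps$. Since $T$ and $\eps$ are arbitrary, $\{(B_n,X_n)\}$ is tight.

Let $(B,X)$ be a limit point, and define $v$ by \eqref{Lap}. By \eqref{vconv} and Lemma~\ref{comp}(2), we may pass to the limit in \eqref{eqn}. This gives $\Psi(v,g)=h$. By Lemma~\ref{uniq}, the limit point is unique in law. Finally $v^{0,\iota}\ne0$ because $\Psi(0,0)=0$, so $\PP(B\ne0)>0$. \qed

\subsection{Proof for Theorem~\ref{T2}(1)}

\emph{Existence.} Define $\Psi^{(m)}$ by making three changes in \eqref{LK}. Replace $(a,b)$ by $(0,a+b)$, replace $\Pi$ by $\Pi^{(m)}=\Pi|_{(1/m,m]}+am\delta_{1/m}$, and replace $N$ by its restriction $N^{(m)}$ to $\{|\mu|_m+|\eta|_m>1/m\}$. Then $\Psi^{(m)}\to\Psi$. Both new measures are finite, so for some $\beta_1,\beta_2\ge0$,
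\[
\Psi^{(m)}(f,g)=(\beta_1-\beta_2)f+cf^2+G,\qquad G=-f*\Pi^{(m)}-g*\rho+\int\big(e^{-f*\mu-g*\eta}-1\big)dN^{(m)}.
\]
Take $k$ large and then $\gamma$ large. By default, an individual has one child at age $0$ and characteristic $\rho/(\gamma k)$. At most one of the following changes is made to its life.
\begin{itemize}
\item With probability $(ck+\beta_1)/\gamma$, the child is removed.
\item With probability $(ck+\beta_2)/\gamma$, a second child is added at age $0$.
\item With probability $\Pi^{(m)}(dx)/\gamma$, a child is added at age $x$.
\item With probability $N^{(m)}(d\mu,d\eta)/(\gamma k)$, a Poisson process of children with intensity $k\mu$ is added, and $\eta$ is added to the characteristic.
\end{itemize}
Finally, delay all births by $\eps>0$, which rules out explosion. As $\eps\to0$ and then $\gamma\to\infty$, the operator \eqref{Psin} tends to
\[
(ck+\beta_1)f+(1-f/k)\big(G-(ck+\beta_2)f\big).
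\]
This tends to $\Psi^{(m)}(f,g)$ as $k\to\infty$. All these limits are uniform over the $(f,g,t)$ for which $f$ and $g$ vanish on $(-\infty,t-m]$ and $f,|f'|,g\le m$ on $(-\infty,t]$. Choosing the parameters so that the error on this set is at most $1/m$ gives the required sequence.

\emph{Uniqueness.} Suppose that conservative mechanisms $\Psi$ and $\hat\Psi$ give the same law. Fix $T>1$, and take $f\in\C^1$ and $g\in\C$ vanishing on $(-\infty,1]$. Let $v=v^{0,\lambda\iota}$ with $\lambda>0$. For $z\ge0$, put
\[
h_z=\Psi(v+zf,zg)=\lambda\iota+z\mathcal Af+\mathcal R(v+zf,zg)-\mathcal R(v,0),
\]
and define $\hat h_z$ in the same way from $\hat\Psi$. The function $h_z$ is continuous and equals $\lambda\iota$ on $(-\infty,1]$. For small $z$ it is positive on $[1,T]$. Lemma~\ref{uniq} then shows that $v+zf=v^{zg,h_z^+}$ on $(-\infty,T)$.

This Laplace exponent is the same for both mechanisms. Hence $\hat h_z=h_z$ on $(-\infty,T)$ for small $z$. Both sides are analytic in $z>0$, so they also agree at $z=1$. As $\lambda\to0$ we have $v\to0$ locally uniformly, and we obtain $\Psi(f,g)=\hat\Psi(f,g)$. Since both operators commute with shifts, $\Psi=\hat\Psi$. \qed\section{Necessity of the convergence criterion}\label{S5}

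We treat two situations together.
\begin{enumerate}
\item[(i)] Statement (1) of Theorem~\ref{T1} holds. Choose $T_0\ge1$ with $\PP(B([0,T_0))>0)>0$, and put $v_n^\lambda=v_n^{0,\lambda\iota}$.
\item[(ii)] The assumption of Theorem~\ref{T2}(2) holds. Choose $T_0\ge1$ with $\PP(X([0,T_0))>0)>0$, and put $v_n^\lambda=v_n^{\lambda\iota,0}$. For large $n$, define $\gamma_n$ by
\[
\gamma_nk_n\,\E\big[1\wedge|\chi_n|_{T_0}\big]=1.
\]
\end{enumerate}

\begin{proposition}\label{nec}
In both cases Condition~\ref{Cond} holds, and every limit point of $\{\Psi_n\}$ is conservative.
\end{proposition}

\begin{proof}
The functions $v_n^\lambda$ are non-decreasing. By \eqref{vconv}, they converge locally uniformly to continuous functions $v^\lambda$. We have $v^1(T_0)>0$, and $v^\lambda\to0$ as $\lambda\to0$. By concavity, $v_n^\lambda\ge\lambda v_n^1$ for $\lambda\le1$. Moreover,
\begin{equation}\label{source}
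\Psi_n(v_n^\lambda,0)\ge0\ \text{ on }\mathbb R,\qquad \Psi_n(v_n^1,0)\le C\ \text{ on }(-\infty,T_0].
\end{equation}
In case (i) this follows from \eqref{eqn}, because $B_n(\{0\})\ge1/\gamma_n$ forces $\liminf\gamma_n>0$. In case (ii) it follows from the choice of $\gamma_n$ and the following consequence of \eqref{eqn}:
\begin{equation}\label{src2}
\Psi_n(v_n^{g,0},0)=\int P_nv_n^{g,0}\cdot(1-e^{-g*\eta})\,dN_n .
\end{equation}

\emph{Step 1: reproduction.} Fix $T\ge1$. Choose $\lambda\in(0,1/2)$ so small that
\[
v^\lambda(T+2T_0)\le\tfrac14e^{-T_0}v^1(T_0).
\]
Put $f_n=v_n^1$ and $\tilde f_n=v_n^\lambda(\cdot+T+T_0)$. For large $n$,
\begin{equation}\label{low}
\tilde f_n\ge\lambda f_n(T_0)\ge\tfrac12\lambda v^1(T_0)\quad\text{on }[-T,\infty).
\end{equation}
Let $t_n$ maximize $e^{-t}f_n(t)/\tilde f_n(t)$ over $[0,T_0]$, and set $\vartheta_n=\tilde f_n(t_n)/f_n(t_n)$. Evaluating the ratio at $T_0$ shows that the maximum is at least $2$ for large $n$. With \eqref{low}, this gives
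\[
\lambda\le\vartheta_n\le\tfrac12,\qquad f_n(t_n)\ge\lambda v^1(T_0).
\]
By maximality, and because $f_n$ vanishes on $(-\infty,0]$,
\[
\tilde f_n(t_n-x)-\vartheta_nf_n(t_n-x)\ge(1-e^{-x})\tilde f_n(t_n-x),\qquad x\ge0.
\]
In view of \eqref{low} and the uniform convergence of $f_n$, Lemma~\ref{key} applies at $t_n$ with some $\delta$ independent of $n$. Together with \eqref{source}, it gives
\begin{equation}\label{wb}
\sup_n\int w_{n,T}(\mu,0)\,dN_n<\infty\quad\text{for every }T.
\end{equation}

\emph{Step 2: the remaining bounds.} Take a smooth $\varphi\ge0$ supported in $(0,T_0)$ with $\int\varphi v^1>0$, and integrate $\Psi_n(v_n^1,0)$ against it. By \eqref{source}, \eqref{wb}, \eqref{lin} and \eqref{R0}, we get $b_n\int\varphi v_n^1=O(1)$. So $b_n$ is bounded.

In both cases the functions $v_n^{\iota,0}$ are locally bounded uniformly in $n$. Integrate \eqref{src2}, with $g=\iota$, against a smooth probability density supported in $[T+1,T+2]$. The left side is bounded. For large $n$, the right side is at least
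\[
C^{-1}\int_{\{|\mu|_{T+2}\le1\}}\big(1\wedge|\eta|_T\big)\,dN_n .
\]
Together with \eqref{wb}, this proves (C1).

For (C2), let $u_n=v_n^{\lambda\iota,\lambda\iota}$ in case (i) and $u_n=v_n^{\lambda\iota,0}$ in case (ii). Then $\Psi_n(u_n,\lambda\iota)\ge0$, and $u_n\ge\lambda v^1(T_0)/2$ on $[T_0,\infty)$ for large $n$. Integrate against a smooth probability density supported in $[T+T_0,T+T_0+1]$. For small $\lambda$ and large $n$, the estimates \eqref{lin}--\eqref{Rbig} give
\[
N_n\big(|\mu|_T+|\eta|_T\ge C/\lambda\big)\le C\,u_n(T+T_0+1),
\]
with $C$ independent of $\lambda$. The right side vanishes as $n\to\infty$ and then $\lambda\to0$. This proves (C2).

\emph{Step 3: limit points are conservative.} Let $\Psi$ be a limit point, and use Lemma~\ref{comp}(2) in \eqref{eqn}. In case (i) we get $\Psi(v^\lambda,0)=\lambda\iota$. In case (ii) we get $\Psi(v^\lambda,\lambda\iota)=0$, so that
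\[
\Psi(v^\lambda,0)=\lambda\iota*\rho+\int e^{-v^\lambda*\mu}\big(1-e^{-\lambda\iota*\eta}\big)dN .
\]
This is positive on $[T_0+1,\infty)$, because the choice of $\gamma_n$ gives
\[
\iota*\rho+\int(1-e^{-\iota*\eta})\,dN=-\lim_n\Psi_n(0,\iota)\ge1-e^{-1}
\]
on that half-line. Thus in both cases $\Psi(v^\lambda,0)$ is continuous, and positive on $[T_0+1,\infty)$. Take $\lambda$ small and then $\eps$ small. By \eqref{moll}, the function $f=(q_\eps*v^\lambda)(\cdot+T_0+1)$ shows that $\Psi$ is conservative.
\end{proof}

\noindent\textsc{Proof for Theorem~\ref{T1}: necessity.}
Assume (1). By Proposition~\ref{nec} and Lemma~\ref{comp}, every subsequence of $\{\Psi_n\}$ has a further subsequence converging to a conservative mechanism. By the sufficiency part, each such mechanism gives the law of $(B,X)$. By Theorem~\ref{T2}(1) they all coincide. \qed

\medskip\noindent\textsc{Proof for Theorem~\ref{T2}(2)--(3).}
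Claim (2) follows from Proposition~\ref{nec} and Lemma~\ref{comp}.

Under \eqref{alive} we have $|\chi_n|_T\le T/z_n\to0$. So the measure $N$ constructed in Lemma~\ref{comp} is carried by $\{\eta=0\}$, and $\Psi(f,g)=\Psi(f,0)-g*\rho$. Hence $v^{g,h}=v^{0,h+g*\rho}$, which means that $X=\rho*B$. Finally, $g*\rho=-\lim\Psi_n(0,g)$ shows that $\rho$ is the vague limit of $\gamma_nk_nz_n^{-1}\PP(\ell_n>t)\,dt$. These measures have non-increasing densities, so $\rho$ has the stated form. \qed

\section{Stochastic Volterra equation and weak uniqueness}\label{S6}

In this section $\Psi$ is regular. The operator $\V$ is increasing and convex, and it commutes with shifts. Hence, for measurable $f\ge0$, a probability measure $\pi$ and $L\ge1$,
\begin{equation}\label{Jensen}
\V(f*\pi)\le(\V f)*\pi,\qquad \V(Lf)\le L^2\,\V f .
\end{equation}
If $f$ vanishes on $(-\infty,0)$ and $f\le L$ on $[0,T]$, the convexity of $\phi$ gives
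\begin{equation}\label{Vb}
\int_0^T\V f\,dt\le\omega(L)\int_0^Tf\,dt,\qquad \omega(L)=cL+\frac1L\int\phi(L|\mu|_T)\,\nu(d\mu).
\end{equation}
Here $\omega(0+)=0$, and $\omega(L)\le CL$ for $L\ge1$.

\begin{lemma}\label{atom}
We have $\E[B]=U$, and $B$ is almost surely diffuse.
\end{lemma}

\begin{proof}
By \eqref{VIE},
\[
0\le U*h-\lambda^{-1}v^{0,\lambda h}\le\lambda^{-1}U*\V(\lambda U*h),
\]
and the right side vanishes as $\lambda\to0$. This proves the first claim.

Put $h=\eps q_\eps$, $m=U*h$ and $v=v^{0,h}\le m$. Then
\[
\E[\phi(h*B)]=e^{-v}-1+m=\phi(v)+U*\V v\le m^2+U*\V m .
\]
We have $\int_0^Tm\,dt\le\eps W(T)$. Also $m\to0$ locally uniformly as $\eps\to0$, because $U$ is diffuse. By \eqref{Vb}, $\E\int_0^T\phi(h*B)\,dt=o(\eps)$. On the other hand, by Jensen's inequality, an atom of size $z$ in $[0,T-\eps]$ makes this integral at least $\eps\phi(z)$. So there are no atoms.
\end{proof}

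Both parts of Theorem~\ref{T3} go through the identity
\begin{equation}\label{SVEh}
h*B(t)=U*h(t)+\int_0^tU*h(t-s)M(ds)+\int_0^t\!\!\int U*h*\mu(t-s)\,\widetilde J(ds,d\mu).
\end{equation}

\subsection{Proof for Theorem~\ref{T3}: existence}

\emph{Step 1: the noise.} Take CMJ-processes with $\Psi_n\to\Psi$, and write $k=k_n$ and $\gamma=\gamma_n$. Number the individuals one at a time. At each step, choose an earliest born among the unnumbered ancestors and the unnumbered children of numbered individuals. After extinction, put $\sigma_i=\infty$ and use further independent lives. Then the $\xi_{n,i}$ are i.i.d., and $\sigma_i$ is determined by the first $i-1$ of them.

For $H\in C_c^1([0,\infty))$, with $H(\infty)=0$, put
\[
y_i(H)=\frac1k\Big(\int H\,d\xi_{n,i}-H(0)\Big),\qquad Y_n(r,H)=\sum_{i\le\gamma kr}y_i(H).
\]
Every individual is either an ancestor or a child, so
\begin{equation}\label{count}
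H(0)+\sum_iy_i\big(H(\sigma_i+\cdot)\big)=0 .
\end{equation}
Let $H(x)=f(-x)$ with $f\in\C^1$, and let $f_n=k(1-e^{-f/k})$. Then
\[
\E\big[e^{-y_1(H)}\big]=1+(\gamma k)^{-1}e^{f(0)/k}\Psi_n(f_n,0)(0).
\]
By \eqref{lin} and \eqref{Rlip}, it follows that $\E[e^{-Y_n(r,H)}]\to e^{r\Psi(f,0)(0)}$. By linearity in $H$ and the continuity theorem for Laplace transforms, the finite-dimensional distributions of $Y_n$ converge to those of
\[
Y(r,H)=-r\,\mathcal Df(0)+\sqrt{2c}\,H(0)\beta_r+\int_0^r\!\!\int\Big(\int H\,d\mu\Big)\widetilde{\mathcal N}(dr',d\mu).
\]
Here $\beta$ is a Brownian motion, and $\mathcal N$ is an independent Poisson random measure with intensity $dr\,\nu(d\mu)$.

Let $\sigma(r)=\inf\{t:A(t)\ge r\}\in[0,\infty]$. Choose a countable dense set $\mathcal Q\subset(0,\infty)$ of points at which $\sigma$ is almost surely continuous. Choose a countable family $\mathcal H$ that contains, for each integer $T$, a $C^1$-dense set of functions supported in $[0,T]$. Along a subsequence, $B_n$ and $(Y_n(r,H))_{r\in\mathcal Q,H\in\mathcal H}$ converge jointly. The jumps and the continuous part of $Y$ determine $\mathcal N$ and $\sqrt c\,\beta$.

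The increments of $Y$ after $r$ are independent of $(Y|_{[0,r]},A\wedge r)$, since this holds before the limit. Hence $\beta$ and $\mathcal N$ are a Brownian motion and a Poisson measure in the filtration generated by these variables. The $A(t)$ are stopping times of its usual augmentation.

\emph{Step 2: passage to the limit in \eqref{count}.} Let $G$ be supported in $[0,T]$, let $\mu=\xi_{n,1}/k$, and let $L\ge1$. By (C1),
\begin{equation}\label{mom}
\gamma k\,\big|\E[y_1(G);|\mu|_T\le L]\big|\le C_L\|G\|_{C^1},\qquad
\gamma k\,\E[y_1(G)^2;|\mu|_T\le L]\le C_L\|G\|_{C^1}^2 .
\end{equation}
Indeed, $y_1(G)$ differs from $G(0)(|\mu|_T-1/k)$ by at most $\|G\|_{C^1}\int_{[0,T]}x\,\mu(dx)$. The $N_n$-integral of $|\mu|_T-1/k$ over $\{|\mu|_T\le L\}$ is $-b_n+O(1)$. Its square equals $|\mu|_T(|\mu|_T-1/k)-(|\mu|_T-1/k)/k$.

Fix a smooth $H$ supported in $[0,T]$, with $T$ an integer, and fix $r\in\mathcal Q$. Take a partition of $[0,r]$ by points $r_j\in\mathcal Q$ with mesh at most $\delta$. Take a step function $G:[0,\infty]\to\mathcal H$, with values supported in $[0,T]$, that is within $\delta$ of $s\mapsto H(s+\cdot)$ in $C^1$. We choose its jumps to avoid the atoms of the laws of the $\sigma(r_j)$. For $\gamma kr_j<i\le\gamma kr_{j+1}$, replace $H(\sigma_i+\cdot)$ by $G(\sigma_{\lceil\gamma kr_j\rceil})$. On the first interval, replace it by $0$.

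The resulting finite combination of increments of $Y_n$ converges to the same expression in $(Y,\sigma)$. The errors $G_i$ made in the integrands are bounded and predictable. The sequence $\sigma_i$ is monotone, and $s\mapsto H(s+\cdot)$ has bounded variation in $C^1$. Therefore $(\gamma k)^{-1}\sum_{i\le\gamma kr}\|G_i\|_{C^1}\le C\delta$ for large $n$. By \eqref{mom},
\[
\PP\Big(\Big|\sum_{i\le\gamma kr}y_i(G_i)\Big|>\eps\Big)\le C_L\sqrt\delta/\eps+rN_n(|\mu|_T>L).
\]
The corresponding error in the integral against $Y$ also vanishes as $\delta\to0$. The terms of \eqref{count} with $i>\gamma kr$ are zero on $\{|B_n|_T\le r\}$. Let $n\to\infty$, $\delta\to0$, $L\to\infty$ and $r\to\infty$, in this order. We obtain
\[
H(0)+\int_0^\infty Y\big(dr,H(\sigma(r)+\cdot)\big)=0 .
\]

\emph{Step 3: time change.} Put $M_t=\sqrt{2c}\,\beta_{A(t)}$ and $J((0,t],\cdot)=\mathcal N((0,A(t)],\cdot)$. Since $A$ is continuous by Lemma~\ref{atom}, these have the required bracket and compensator. Take $H=U*h(t-\cdot)$ with $h\in\C_0$ smooth. Because $\mathcal D(U*h)=h$, the last display becomes \eqref{SVEh}. Letting $h\uparrow\mathbf 1_{(0,\infty)}$ gives \eqref{SVE}. \qed

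\subsection{Proof for Theorem~\ref{T3}: uniqueness}

Let $A$ be a weak solution, and put $B=dA$. Linear combinations of \eqref{SVE} give \eqref{SVEh} for step functions $h$ on $[0,\infty)$. Uniform approximation extends it to continuous functions of either sign. Fix $t$ and $h\in\C_0$, and let $v=v^{0,h}$. For $r\le t$, put
\[
\mathcal E_r=\exp\Big\{-\int_0^rv(t-s)M(ds)-\int_0^r\!\!\int v*\mu(t-s)\widetilde J(ds,d\mu)-\int_0^r\V v(t-s)A(ds)\Big\}.
\]
Apply \eqref{SVEh} to $h-\V v$ and use \eqref{VIE}. This gives $\mathcal E_t=e^{v(t)-h*B(t)}$, so it suffices to show that $\E[\mathcal E_t]=1$.

The process $\mathcal E$ is the stochastic exponential of
\[
-\int_0^\cdot v(t-s)M(ds)+\int_0^\cdot\!\!\int\big(e^{-v*\mu(t-s)}-1\big)\widetilde J(ds,d\mu),
\]
whose predictable bracket is at most $CA$. In particular $\E[\mathcal E_t]\le1$. The stochastic exponential of a local martingale with bounded predictable bracket is a true martingale \cite{LM}. So $\mathcal E$ is a martingale when stopped at $\tau_L=\inf\{r:A(r)\ge L\}$.

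Let $V_r$ be the right side of \eqref{SVE} with both integrals stopped at $r$. Since $\E[A(t)]<\infty$, the process $V$ is a martingale. It ends at $A(t)$, so $V_r\ge A(r)$. Since $v\ge0$ and $W\ge0$, the compensator of $[\mathcal E,V]$ is non-increasing. Hence $\mathcal EV$ is a non-negative supermartingale, and $L\,\E[\mathcal E_{\tau_L};\tau_L\le t]\le W(t)$. Therefore
\[
1=\E[\mathcal E_{t\wedge\tau_L}]\le\E[\mathcal E_t]+W(t)/L .
\]
Letting $L\to\infty$ completes the proof. \qed

\section{Existence and convergence of densities}\label{S7}

Write $\nabla_\eps f=f-q_\eps*f$. Let $f\ge0$ vanish on $(-\infty,0)$, and let $L\ge1$. Splitting $f=f\wedge L+(f-L)^+$ and using \eqref{Jensen} and \eqref{Vb} gives
\begin{equation}\label{mod}
\int_0^T\V(|\nabla_\eps f|)\,dt\le CL\sup_{0\le s\le\eps}\int_0^T|f(t)-f(t-s)|\,dt+C\int_0^T\V\big((f-L)^+\big)dt .
\end{equation}
Under the assumptions of Theorem~\ref{T5}, the same argument applies to $\V_n$, with $C$ independent of $n$.

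\subsection{Proof for Theorem~\ref{T4}}

If $B$ is almost surely absolutely continuous, then so is $U=\E[B]$. We may therefore assume that $U$ has a density $u$. Condition \eqref{test} says that $\int_0^1\V u\,dt<\infty$.

Let $Z$ be a jointly measurable density of the absolutely continuous part of $B$. By Lebesgue's differentiation theorem, $q_\eps*B(t)\to Z(t)$ almost surely for almost every $t$. Hence
\begin{equation}\label{dirac}
v_{\lambda,\eps}:=v^{0,\lambda q_\eps}=\lambda u*q_\eps-U*\V v_{\lambda,\eps}
\end{equation}
converges almost everywhere to $v_\lambda=-\log\E[e^{-\lambda Z}]$. The convergence also holds in $L^1_{\rm loc}$, because $0\le v_{\lambda,\eps}\le\lambda u*q_\eps$ and the upper bound converges in $L^1_{\rm loc}$.

\emph{Step 1: if $\int_0^T\V u\,dt<\infty$, then $B$ is absolutely continuous on $[0,T]$.} By \eqref{Jensen}, we have $\V v_{\lambda,\eps}\le\V(\lambda u)*q_\eps$. Integrate \eqref{dirac} and let $\eps\to0$. Since $v_\lambda\le\lambda\E[Z]$,
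\[
\int_0^T\E[Z]\,dt\ge W(T)-W(T)\int_0^T\frac{\V(\lambda u)}{\lambda}\,dt .
\]
The last integral vanishes as $\lambda\to0$, by dominated convergence. Thus the absolutely continuous part carries all of the mean $W(T)$.

\emph{Step 2: either $B$ is singular, or $\int_0^T\V u\,dt<\infty$ for every $T$.} Since $v_{1,\eps}\ge0$, integrating \eqref{dirac} over $[0,T+1]$ gives
\[
W(1)\int_0^T\V v_{1,\eps}\,dt\le W(T+1).
\]
So $\V v_{1,\eps}(t)\,dt$ converges vaguely to some $F\in\M$ along a sequence $\eps\to0$. By Fubini's theorem and Fatou's lemma, $\int_0^T\V v_1\,dt<\infty$. Passing to the limit in \eqref{dirac} gives
\[
v_1=u-u*F\quad\text{almost everywhere.}
\]
If $F(\{0\})\ge1$, then $v_1=0$ almost everywhere, so $B$ is almost surely singular.

Otherwise, for each $T$ we have $\int_{[0,T]}e^{-zx}F(dx)<1$ when $z$ is large. Hence $R=\sum_{j\ge0}F^{*j}$ belongs to $\M$, and $u=v_1*R$. By \eqref{Jensen},
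\[
\int_0^T\V u\,dt\le|R|_T^2\int_0^T\V v_1\,dt<\infty .
\]

\emph{Step 3: conclusion.} If \eqref{test} fails, then $B$ is singular by Step 2. If \eqref{test} holds, Step 1 with $T=1$ excludes the first alternative of Step 2. Step 1 then applies for every $T$.

To obtain \eqref{SVEZ}, take $h=q_\eps$ in \eqref{SVEh}. By \eqref{mod},
\[
\E\int_0^T\V(|\nabla_\eps u|)*B(t)\,dt\le W(T)\int_0^T\V(|\nabla_\eps u|)\,dt\to0 .
\]
Similarly $\E\int_0^T(\V u)*B(t)\,dt<\infty$. So the stochastic integrals in \eqref{SVEZ} exist for almost every $t$. Along a sequence $\eps\to0$, they are the limits in probability of those in \eqref{SVEh}. \qed

\subsection{Proof for Theorem~\ref{T5}}

Number the individuals as in Section~\ref{S6}, and identify $\chi_{n,i}$ with its density. Put $\zeta_i=\chi_{n,i}+m_n*\xi_{n,i}/k_n$. The branching property gives $\E[\zeta_i]=m_n/k_n$. The counting argument behind \eqref{count} then gives
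\[
Z_n=m_n+\sum_i\big(\zeta_i-\E[\zeta_i]\big)(\cdot-\sigma_i).
\]
On $\{|B_n|_T\le r\}$, only the terms with $i\le\gamma_nk_nr$ contribute on $[0,T]$. Let $\Sigma_n$ be their sum. For almost every $t$, $\nabla_\eps\Sigma_n(t)$ is a sum of martingale differences.

Since $\phi'$ is concave, the function $\Phi(x)=\phi(|x|)$ satisfies
\[
\Phi(x+y)\le\Phi(x)+\Phi'(x)y+2\Phi(y);
\]
compare \cite{TV}. Centering a random variable multiplies its $\Phi$-moment by at most $4$. Therefore
\[
\E\int_0^T\Phi(\nabla_\eps\Sigma_n)\,dt\le8r\gamma_nk_n\,\E\int_0^T\Phi(\nabla_\eps\zeta_1)\,dt
\le Cr\Big(\frac{\gamma_nk_n\E[|\chi_n|_T]}{z_n}+\int_0^T\V_n(|\nabla_\eps m_n|)\,dt\Big).
\]
The first term vanishes as $n\to\infty$, by (C1). The second vanishes as $n\to\infty$ and then $\eps\to0$, by \eqref{mod} and the assumptions. So does $\|\nabla_\eps m_n\|_{L^1([0,T])}$. Since $|B_n|_T$ is tight, we conclude that
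\[
\lim_{\eps\to0}\limsup_{n\to\infty}\PP\big(\|Z_n-q_\eps*X_n\|_{L^1([0,T])}>\delta\big)=0\quad\text{for every }\delta>0 .
\]
For each $\eps$, the sequence $q_\eps*X_n$ converges in law in $L^1([0,T])$. Hence $\{Z_n\}$ is tight in that space, and every limit point is the density of a measure with the law of $X$. \qed

\section{Application to local times of stable processes}\label{S8}

\emph{The process of \cite{Xu}.} Consider a spectrally positive stable process with index $1+\alpha\in(1,2)$, drift $-b_0\le0$ and L\'evy measure $\nu_\alpha$, whose tail we denote by $\bar\nu_\alpha$. Take $a=c=0$ and $\Pi=0$. Let $\nu$ be the image of $\nu_\alpha$ under $y\mapsto\mathbf 1_{[0,y]}(x)dx$, and choose $b$ so that
\[
\mathcal Df=b_0f+\int_0^\infty\big(f-f(\cdot-x)\big)\bar\nu_\alpha(x)\,dx .
\]
Then $W$ is the scale function of the stable process, and $u*\mu(t)=W(t)-W(t-y)$.

In Remark~\ref{imm}, take $I(dx)=\sum_j\mathbf 1_{[0,y_j]}(x)dx$, where the $y_j$ form a Poisson process with intensity $\zeta\bar\nu_\alpha(y)dy$. The Laplace functional becomes
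\[
\exp\Big\{-\zeta\int_0^\infty\Big(1-e^{-\int_{t-y}^tv(s)ds}\Big)\bar\nu_\alpha(y)\,dy\Big\},\qquad v=W'*(h-\V v).
\]
This is the Laplace functional found in \cite{Xu} for the local times at the inverse local time $\zeta$, conditioned on that time being finite.

\emph{Neighbouring processes.} These local times belong to a family in which fertility depends on life-length. For $p>\alpha$, let $\nu$ be the image of $y^{-1-\alpha-p}dy$ under $y\mapsto y^{p-1}\mathbf 1_{[0,y]}(x)dx$. For every $p$, the measure $\bar\Pi$ is proportional to $x^{-1-\alpha}dx$. So we may choose $b$ such that $u(t)$ is proportional to $t^{\alpha-1}$.

Then $u*\mu(t)$ is of order $y^{p-1}t^\alpha$ for $t\le y$, and of order $y^pt^{\alpha-1}$ for $t\ge y$. If $\alpha+p>1$, the square in \eqref{test} is integrable. If $\alpha+p\le1$, the region $y\le t\le2y$ already contributes $\int_{0+}dy/y=\infty$. By Theorem~\ref{T4}, the limit is a function when $\alpha+p>1$ and a singular measure otherwise. Local times correspond to $p=1$.

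\emph{The choice of topology.} Lambert and Simatos \cite{LS} consider spectrally positive compound Poisson processes $Y_n$ with drift $-1$ that do not drift to $+\infty$, such that $Y_n(n\,\cdot)/s_n$ converges to a L\'evy process. They prove Skorokhod convergence of the local times for Pareto jumps. They leave open whether it holds whenever the limiting local times are continuous. The following example shows that it does not.

Start from their Pareto sequence. Let $\mathsf P$ be an independent Poisson process of rate one, and put
\[
\hat Y_n(t)=Y_n(t/2)+\delta_n\mathsf P\big(t/(2\delta_n)\big)-t/2,\qquad\delta_n\to0 .
\]
This process has drift $-1$ and non-positive mean. It has the same stable limit as $Y_n$, run at half speed. By \cite{Lambert,LS}, its local times form a binary CMJ-process in which every individual bears children of life-length $\delta_n$ at rate $1/(2\delta_n)$.

The residual lives of the ancestors follow the stationary excess law of the jumps. So, with probability tending to one, some ancestor is alive throughout $[0,1]$. The maximal population on $[0,1]$ then dominates the maximum of $\lfloor1/\delta_n\rfloor$ independent Poisson variables of mean $1/2$. If $\delta_n\to0$ fast enough, this maximum exceeds $n^2$ with probability tending to one. The normalizing constant is only $n/s_n$, so the rescaled local times are not tight in the Skorokhod topology. The criterion of Theorem~\ref{T1} therefore cannot imply convergence in that topology, even for the process of \cite{Xu}.

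\end{document}
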